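\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sF}{\mathsf{F}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Dissipation and high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a Gaussian noise $\xi$ on $\R_+\times\R^d$ that is white in time and has finite range in space, we study the total mass $m_t$ of the solution to
\[
\partial_t u=\tfrac12\Delta u+\lambda u\xi,
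\]
started from the heat kernel of variance $\beta t$, where $\beta>0$ is arbitrary. We show that throughout the phase of exponential dissipation, the law of $\log m_t$, centered and scaled, tends to the Gumbel law as first $t\to\infty$ and then $d\to\infty$. All moments converge. The scale is identified exactly in terms of the mean square displacement of the associated directed polymer.
\end{abstract}

\section{Introduction}

Let $W$ be a space-time white noise on $\R_+\times\R^d$. Let $\phi\ge0$ be a smooth radial function with $\int\phi^2=1$ that vanishes for $|x|\ge R/2$, and put $\xi:=\phi*W$, the convolution being in space. We are concerned with the It\^o equation
\begin{equation}\label{SHE}
\partial_tu_t(x)=\tfrac12\Delta u_t(x)+\lambda u_t(x)\xi_t(x)\qquad[t>0,\ x\in\R^d],
\end{equation}
where $\lambda>0$ measures the disorder. Write $m^0_t:=\int u_t(x)\,\d x$ for the total mass when $u_0=\delta_0$.

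Chen, Cranston, Khoshnevisan and Kim \cite{CCKK} studied nonlinear lattice versions of \eqref{SHE}. They proved that when $d\ge3$ the total mass tends to zero above a critical value of $\lambda$, and does not do so below it. For \eqref{SHE} itself see Mukherjee, Shamov and Zeitouni \cite{MSZ}. By superadditivity, the limit
\[
f:=\lim_{t\to\infty}t^{-1}\E\log m_t^0\in[-\lambda^2/2\,,0]
\]
exists.

\begin{definition}
Equation \eqref{SHE} is \emph{exponentially dissipative} if $f<0$.
\end{definition}

This holds in every dimension once $\lambda$ is large; see Lacoin \cite{Lacoin}. For discrete polymers, Junk and Lacoin \cite{JL} have shown that dissipation is always exponential.

Our subject is the law of the fluctuations around this exponential decay. For space-time white noise on the line it is asymptotically a Tracy--Widom law \cite{ACQ}. We know of no limit law in the dissipative phase, at fixed $\lambda$, when $d\ge2$. The purpose of this paper is to find the law when $d$ is large.

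Let $G_t$ denote the heat kernel. Fix $\beta>0$, as small as one likes, and let $m_t$ be the total mass at time $t$ when $u_0=G_{\beta t}$. Thus a unit mass leaves the origin, diffuses freely for time $\beta t$, and is then exposed to the noise for time $t$. By the Feynman--Kac formula,
\[
m_t=\int\e^{H(X)}\nu(\d X),\qquad
H(X):=\lambda\int_0^t\!\!\int\phi(y-X_r)\,W(\d r\,\d y)-\frac{\lambda^2t}2,
\]
where $\nu$ is the law of Brownian motion with initial density $G_{\beta t}$. The \emph{Gibbs measure} of the directed polymer is $m_t^{-1}\e^H\nu$, and $\langle\cdot\rangle$ is its expectation. Define
\[
v_t:=\sup_{0\le r\le t}\frac{\E\langle|X_r|^2\rangle}{(\beta t+r)\,d}.
\]
This is the factor by which the noise enlarges the mean square displacement. Let $\Gamma$ be a Gumbel variable: $\P\{\Gamma\le x\}=\exp(-\e^{-x})$.

\begin{theorem}\label{th:main}
For every $d$ choose $\phi$ and $\lambda$, in any manner, so that \eqref{SHE} is exponentially dissipative. There are finite times $T_d$ such that, for every choice of $t=t_d\ge T_d$, we have $v_t\to\infty$ and
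\[
\frac{\log m_t-\E\log m_t}{v_t}\longrightarrow\Gamma-\E\Gamma\qquad\text{as }d\to\infty,
\]
in distribution and with all moments.
\end{theorem}

\begin{remark}
The theorem does not cover $\beta=0$, where we expect the initial stretch of the noise to add a random shift. Nor does it assert convergence as $t\to\infty$ for a fixed $d$. It says that all limit points are close to the Gumbel law when $d$ is large.
\end{remark}

Since $t_d$ is unrestricted from above, time may be sent to infinity first. For example,
\begin{equation}\label{amp}
\lim_{d\to\infty}\limsup_{t\to\infty}\left|\frac{\mathrm{Var}(\log m_t)}{v_t^2}-\frac{\pi^2}6\right|=0,
\end{equation}
and the skewness of $\log m_t$ tends to $1.1395\ldots$ in the same sense. Equation \eqref{amp} is the KPZ scaling relation between the two kinds of fluctuation, with an exact amplitude.

The proof shows that the free energies of the competing routes of the polymer form a Poisson process. The obstacle is that two good routes can share part of their way, which makes them dependent. We prove that all nearly optimal routes that meet do so near one and the same nonrandom time. This is deduced from the supermodularity of mutual information.

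Here is how the theorem relates to earlier work. On a tree, extreme values govern the polymer at low temperature, as found by Derrida and Spohn \cite{DS}. M\'ezard and Parisi \cite{MP} predicted one-step replica symmetry breaking for short-range noise at $d=\infty$, and Bouchaud and M\'ezard \cite{BM} tied that picture to Gumbel statistics. The closest rigorous result is that of Ben Arous and Kivimae \cite{BK}. They compute the free energy and overlap law of a related polymer when $d\to\infty$ \emph{before} the length does, and they do not treat fluctuations. For fixed $d$ the known bound on the variance is $O(t/\log t)$ \cite{AZ,GK}; a power saving for planar first-passage percolation is in \cite{BSS}. Simulations of the height distribution for $d\le6$ are in \cite{AOF}.

Several ideas are borrowed. Invariance under independent Gaussian kicks characterizes mixtures of Poisson processes by a theorem of Liggett \cite{Liggett}; compare \cite{RA,BL}. The comparison of polymers in two disjoint tubes is familiar from proofs of the scaling relation \cite{Chatterjee}. Section \ref{sec:frac} combines the coarse graining of Comets and Vargas \cite{CV} with the space-time count behind the exponent $1+2/d$ of Junk \cite{Junk}.

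In what follows $\Ent(\cdot\,|\,\cdot)$ is relative entropy and $I(\cdot\,;\cdot)$ is mutual information. The \emph{entropy inequality} is the bound $\E_{\rm Q}U\le\Ent({\rm Q}|\P)+\log\E_\P\e^U$. In Sections 2 and 3, constants do not depend on $d,t,\phi,\lambda$.

\section{Some technical estimates}

Write $Z:=m_t$, $F:=\log Z$, and $\ell_s(X):=t^{-1/2}X_{ts}$ for $s\in[0\,,1]$. Under $\nu$, the process $\ell_s$ is a Brownian motion that left the origin at time $-\beta$. Two paths \emph{meet} at $s$ if $|X_{ts}-X'_{ts}|\le R$.

A \emph{mode} is a finite real linear combination $\ell$ of the $\ell_s$; it takes values in $\R^d$. Let $c(\ell,\ell')$ be the $\nu$-covariance of the first coordinates of two modes, and $\sigma^2(\ell):=c(\ell,\ell)$. A \emph{unit} mode has $\sigma^2(\ell)=1$. For $p\in\R^d$ put
\[
F_\ell(p):=\log\int\exp\left(H+p\cdot\ell-\tfrac12\sigma^2(\ell)|p|^2\right)\d\nu .
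\]
By the Cameron--Martin formula, this tilt translates $\nu$ by the path $\psi$ with $\ell_s(\psi)=c(\ell_s,\ell)p$. So $F_\ell(p)$ is $F$ computed in the white noise $W(r,y+\psi_r)$, and its Gibbs measure is the translate by $\psi$ of the Gibbs measure for that noise. We refer to this as \emph{shear invariance}.

For $\vartheta\in[0\,,1/2]$ define a joint law of noise and path by
\[
\P_\vartheta(\d W,\d X):=\frac{Z^{\vartheta-1}\e^{H(X)}}{\E Z^\vartheta}\,\P(\d W)\,\nu(\d X).
\]
The noise is biased by $Z^\vartheta$, and $X$ is then drawn from the Gibbs measure. In particular $\P_0$ extends $\P$.

\begin{lemma}\label{lem:gap}
Under $\P_\vartheta$, every mode $\ell(X)$ has a log-concave law. Moreover, let $\mathcal A$ be a nonempty open set of continuous paths and $q$ the Gibbs probability of $X+\mathcal A$. Then
\begin{equation}\label{gap}
\P_\vartheta\{\log(1/q)\le x\}\le\frac{2(x+2)}{\E_\vartheta\log(1/q)}\qquad[x\ge0].
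\end{equation}
\end{lemma}

\begin{proof}
We claim that $J(b):=\E_\vartheta(1-q+q\e^b)^{\vartheta-1}$ is log-concave in $b$.

Replace $\mathbf 1_{\mathcal A}$ by a bounded continuous function $a$, the paths by their polygonal interpolations on a grid, and $W$ by a finite-dimensional projection. Then $\nu(\d X)\propto\e^{-\|X\|^2/2}\d X$ for a Euclidean norm. For fixed $X$ the fields $H(X+\cdot)$ and $H(\cdot)$ have the same law. Hence $J(b)$ is a constant multiple of $\int\E[\e^{V}]\,\d X$, where
\[
V:=H(0)-\frac\vartheta2\|X\|^2-(1-\vartheta)\log\int\e^{H(Y)-(X,Y)-\|Y\|^2/2+b\,a(Y)}\,\d Y .
\]
Since $H$ is affine in $W$, the function $V$ is jointly concave in $(X,W,b)$. Marginals of log-concave functions are log-concave \cite{Prekopa}. Thus $J$ is log-concave, and so is the density of $X$, which is proportional to $\E[\e^V]$ at $b=0$.

Now remove the approximations in reverse order. The weights converge in every $L^k(\P\otimes\nu)$, and Jensen's inequality bounds the negative moments of the partition functions. Log-concavity is preserved in these limits. This proves the claim and the first assertion.

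Because $J$ decreases and $J(0)=1$, log-concavity gives $J(kb)\le J(b)^k$, whence $\int_0^\infty J\le b/(1-J(b))$. On the other hand,
\[
\int_0^\infty J\ge\E_\vartheta\int_0^\infty\frac{\d b}{1+q\e^b}\ge\E_\vartheta\log(1/q).
\]
Finally, $1-J(x+2)\ge(1-\e^{-1})\P_\vartheta\{q\ge\e^{-x}\}$. These three bounds give \eqref{gap}.
\end{proof}

Let $S\subset[0\,,1]$ be a finite union of closed intervals, and let $W_S$ be the noise at the times in $tS$. A star will mean that the noise at all other times has been replaced by a copy that is independent of everything else.

\begin{lemma}\label{lem:harris}
Let $\mathcal B(X)$ be a set of paths, depending measurably on $X$, none of which meets $X$ outside $S$. Under $\P_\vartheta$, the variable $\int_{\mathcal B(X)}\e^H\d\nu$ is stochastically smaller than $\int_{\mathcal B(X)}\e^{H^*}\d\nu$.
\end{lemma}

\begin{proof}
Let $D:=\{(r,y):r\notin tS,\ |y-X_r|>R/2\}$. Condition on $X$ and on the noise outside $D$; these determine $H(X)$. The noise in $D$ then has a density proportional to $Z^{\vartheta-1}$, which is a decreasing function of it because $\phi\ge0$. The integral in question is increasing in the noise in $D$, and otherwise depends only on $W_S$. Now apply Harris's inequality.
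\end{proof}

Define
\[
K(\vartheta):=\log\E Z^\vartheta-\vartheta\E F .
\]
Until the end of Section 3 we consider a sequence of models, indexed by $d\to\infty$, and numbers $\theta=\theta_d>0$ such that
\begin{equation}\label{hyp}
t\ge R^2,\qquad K(\theta)=\sqrt d,\qquad\theta\to0 .
\end{equation}
Put $\sX_s:=\sqrt\theta\,\ell_s(X)$, and let $\mathcal R$ be the event that
\[
|\sX_0|\le C_0\sqrt d\quad\text{and}\quad|\sX_s-\sX_{s'}|\le C_0\sqrt d\,|s-s'|^{1/3}\quad\text{for all }s,s'.
\]

\begin{lemma}\label{lem:reg}
For a suitable constant $C_0$ the following hold.
\begin{enumerate}
\item[(i)] $\Ent(\P_0|\P_\theta)=\sqrt d\le\Ent(\P_\theta|\P_0)$, and $\theta\E|F-\E F|\le4\sqrt d$.
\item[(ii)] $\theta\E_0|\ell(X)|^2\le(1+o(1))\sigma^2(\ell)\,d$, uniformly over all modes.
\item[(iii)] $\P_\theta(\mathcal R^c)\le\e^{-d}$ and $\P_0(\mathcal R^c)\to0$. Under both measures each coordinate of $\sX$ is tight in $C[0\,,1]$. For every rotation-invariant event $A$,
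\begin{equation}\label{slab}
\P_0\left(A\cap\mathcal R\cap\{\textstyle\sup_s|\sX^1_s|>L\}\right)\le CL^{-4}\,\P_0(A).
\end{equation}
\item[(iv)] For each unit mode, and each of $\P_0$ and $\P_\theta$, there is $r>0$ such that $\big||\ell(X)|/r-1\big|>\delta$ has probability at most $C\e^{-\delta^2d/C}$ for all $\delta\in(0\,,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The two entropies are $K(\theta)$ and $\theta K'(\theta)-K(\theta)$. For a convex function $F$ of Gaussian variables, $K(\vartheta)/\vartheta$ is convex; this is a theorem of W.-K. Chen \cite{WKChen}. As $K(\vartheta)/\vartheta$ vanishes at $0$, we get $\theta K'(\theta)\ge2K(\theta)$. Also $\theta\E(F-\E F)_+\le\log(1+\e^{\sqrt d})$ by Jensen's inequality.

By (i) and the entropy inequality,
\begin{equation}\label{transfer}
\P_0(A)\le(\sqrt d+1)/\log(1/\P_\theta(A))\qquad\text{for every event }A.
\end{equation}

(ii) Jensen's inequality and shear invariance give
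\[
\E_\theta\e^{\theta p\cdot\ell}\le\E_\theta\langle\e^{p\cdot\ell}\rangle^\theta=\e^{\theta\sigma^2(\ell)|p|^2/2}.
\]
Integration over a Gaussian $p$ yields
\begin{equation}\label{subg}
\E_\theta\exp\left(\frac{\delta\theta|\ell|^2}{2\sigma^2(\ell)}\right)\le(1-\delta)^{-d/2}\qquad[0<\delta<1].
\end{equation}
Apply the entropy inequality with $\delta=d^{-1/4}$.

(iii) By \eqref{subg}, $\P_\theta\{\theta|\ell|^2>4\sigma^2(\ell)(4d+j)\}\le\e^{-3d-j}$. Apply this to $\ell_0$ and to the $2^j$ dyadic increments of each level $j$, and chain. This bounds $\P_\theta(\mathcal R^c)$, and \eqref{transfer} bounds $\P_0(\mathcal R^c)$. By rotation invariance we may replace $\sX^1$ by $U\cdot\sX$, where $U$ is an independent uniform unit vector. On $\mathcal R$ the fourth moment in $U$ of $U\cdot(\sX_s-\sX_{s'})$ is at most $3C_0^4|s-s'|^{4/3}$. Kolmogorov's criterion gives the rest.

(iv) This is the thin-shell bound for rotation-invariant log-concave laws \cite[Lemma 4.4]{Klartag}. It applies by Lemma \ref{lem:gap}.
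\end{proof}

\section{Proof of Theorem \ref{th:main}}

Theorem \ref{th:frac} below provides $T_d\ge R^2$ such that $K(1/d)>\sqrt d$ for all $t\ge T_d$. Hence \eqref{hyp} holds, with $\theta<1/d$. It is therefore enough to deduce from \eqref{hyp} that
\begin{equation}\label{goal}
\theta v_t\to1\quad\text{and}\quad\theta(F-\E F)\to\Gamma-\E\Gamma,
\end{equation}
in law and with all moments. In doing so we may pass to subsequences freely.

\subsection{Tilted paths}

Fix a unit mode $\ell$ and a median $F_{\rm med}$ of $F$. Let $z$ range over vectors with finitely many nonzero coordinates, not depending on $d$. Given the noise, draw paths $X^z$ independently from the Gibbs measures of $F_\ell(z/\sqrt\theta)$, with $X^0=X$. Put
\[
y(z):=\sqrt\theta\,\ell(X^z),\qquad\Psi(z):=\theta\left(F_\ell(z/\sqrt\theta)-F_{\rm med}\right)+\tfrac12|z|^2 .
\]
By Markov's inequality, given the noise,
\begin{equation}\label{tangent}
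\Psi(z')\ge\Psi(z)+(z'-z)\cdot y(z)-\delta\quad\text{with probability}\ge1-\e^{-\delta/\theta}.
\end{equation}

Suppose that $z\cdot y(0)$ and $z\cdot y(z)$ are tight, and let $q$ be the Gibbs probability of a set $\mathcal B(X)$. Then
\begin{equation}\label{avoid}
\theta\log q\to-\infty\text{ in probability}\quad\Longrightarrow\quad X^z\notin\mathcal B(X)\text{ w.h.p.},
\end{equation}
where ``w.h.p.''\ means with probability tending to one. Indeed, given $(W,X)$, the chance that $X^z\in\mathcal B(X)$ and $z\cdot y(z)\le M$ is at most $q\exp([M+\Psi(0)-\Psi(z)]/\theta)$, and $\Psi(0)-\Psi(z)$ is tight by \eqref{tangent}.

Under $\P_0$, the path $\sX^z$ has the law of $\sX$ plus a fixed Lipschitz function. Thus it enjoys the regularity in Lemma \ref{lem:reg}(iii), and \eqref{avoid} applies.

\subsection{A mode of maximal variance}

\begin{lemma}\label{lem:s0}
Along a subsequence, there is $s_0\in[0\,,1]$ such that the unit mode $\zeta:=\ell_{s_0}/\sqrt{\beta+s_0}$ satisfies
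\begin{equation}\label{eigen}
\theta\,\E_0[\zeta(X)\cdot\ell(X)]/d\to c(\zeta,\ell)\qquad\text{for every mode }\ell .
\end{equation}
Moreover $\theta|\zeta(X)|^2/d\to1$ in $\P_0$-probability, and $\theta v_t\to1$.
\end{lemma}

\begin{proof}
Cut $[0\,,1]$ into $\lfloor d^{1/4}\rfloor$ equal closed blocks. By tensorization of entropy and Lemma \ref{lem:reg}(i), there is a block such that, with $S$ the union of the others,
\[
\E_\theta\left[\theta F-\log\E(Z^\theta\,|\,W_S)\right]\ge d^{1/4}.
\]
Along a subsequence this block shrinks to a point $s_0$. Let $q$ be the Gibbs probability of the paths that do not meet $X$ in the block. By Lemma \ref{lem:harris} and Jensen's inequality,
\[
\theta\E_\theta\log(qZ)\le\theta\E_\theta F^*\le\E_\theta\log\E(Z^\theta\,|\,W_S).
\]
So $\theta\E_\theta\log(1/q)\ge d^{1/4}$. By \eqref{gap}, $\theta\log q\to-\infty$ in $\P_\theta$-probability.

Take $\ell=\zeta$ and $z=xe_1$ with $x\in\R$. Let $\P_\theta^z$ bias the noise by $\exp(\theta F_\zeta(z/\sqrt\theta))$. Its density with respect to $\P_\theta$ is
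\[
D:=\exp\left(\Psi(z)-\Psi(0)-x^2/2\right).
\]
Jensen's inequality and symmetry give $\Ent(\P_\theta|\P^z_\theta)\le x^2/2$. Shear invariance gives the same bound for $\Ent(\P^z_\theta|\P_\theta)$. The first bound shows that the first coordinate of $\sX^z$, which is tight under $\P_\theta^z$, is tight under $\P_\theta$. The second shows that $D$ is uniformly integrable.

By \eqref{avoid}, $X^z$ meets $X$ in the block w.h.p.\ under $\P_\theta$. Since $R\sqrt{\theta/t}\to0$, equicontinuity implies that $y_1(z)-y_1(0)\to0$. Now \eqref{tangent}, used in both directions, gives $\Psi(z)-\Psi(0)-xy_1(0)\to0$. As $\E_\theta D=1$, every limit law of $y_1(0)$ has Laplace transform $\e^{x^2/2}$. So $y_1(0)$ is asymptotically standard normal under $\P_\theta$.

By rotation invariance, the radius in Lemma \ref{lem:reg}(iv) for $\zeta$ and $\P_\theta$ must satisfy $\theta r^2/d\to1$. Then \eqref{transfer} gives $\theta|\zeta|^2/d\to1$ in $\P_0$-probability. With Lemma \ref{lem:reg}(ii) we get $\theta\E_0|\zeta|^2/d\to1$ and $\theta v_t\to1$.

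Finally, the quadratic form $\sigma^2(\ell)-\theta\E_0|\ell|^2/d$ is asymptotically nonnegative and vanishes asymptotically at $\zeta$. Polarization gives \eqref{eigen}.
\end{proof}

From here on we work under $\P_0$ and drop the subscript.

\subsection{Two bounds on information}

Let $N$ be an independent standard normal vector in $\R^d$, and define a faint observation of the path by
\[
\p:=\varepsilon\zeta(X)+\sqrt{\varepsilon/\theta}\,N,\qquad\varepsilon:=d^{-1/4}.
\]
Write $\Delta:=\varepsilon d/2$ and $\Lambda:=\log\E Z^\theta$, and note that $\Lambda=\theta\E F+o(\Delta)$. Lemma \ref{lem:s0} and the capacity bound for a Gaussian channel give
\begin{equation}\label{channel}
\tfrac12\theta\E|\p|^2=\Delta+o(\Delta),\qquad I(W,X;\p)\le\Delta+o(\Delta).
\end{equation}

Let $\mathcal S$ be the countable class of finite unions of closed, possibly degenerate, subintervals of $[0\,,1]$ with dyadic endpoints. Along a subsequence,
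\[
\cI(S):=\lim I(W_S;\p)/\Delta
\]
exists for all $S\in\mathcal S$. The noise is independent over disjoint time intervals, and therefore
\begin{equation}\label{super}
\cI(S\cup S')+\cI(S\cap S')\ge\cI(S)+\cI(S').
\end{equation}
Let $\zeta_S$ be the $\nu$-conditional expectation of $\zeta$ given $(\ell_s)_{s\in S}$. It is a mode. Put $\sigma^2(S):=\sigma^2(\zeta_S)=c(\zeta,\zeta_S)$.

\begin{lemma}\label{lem:upper}
$\cI([0\,,1])=1$, and $\cI(S)\le\sigma^2(S)$ for all $S\in\mathcal S$.
\end{lemma}

\begin{proof}
The shears that correspond to $\zeta$ and $\zeta_S$ agree on $S$. Hence
\[
\Phi(p):=\log\E\big(\e^{\theta F_\zeta(p)}\,\big|\,W_S\big)-\Lambda=\log\E\big(\e^{\theta F_{\zeta_S}(p)}\,\big|\,W_S\big)-\Lambda .
\]
The second form shows that $\Phi(p)+\theta\sigma^2(S)|p|^2/2$ is convex. Since $\E\e^{\Phi(p)}=1$ for nonrandom $p$, the entropy inequality gives
\begin{equation}\label{DV1}
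\E\Phi(0)\le0,\qquad\E\Phi(k\p)\le I(W_S;\p)\quad[k\ge1].
\end{equation}
Its conditional forms, given $W_S$ and given $W$, are
\begin{align}
\theta\E F_\zeta(\p)-\Lambda-\E\Phi(\p)&\le I(W;\p)-I(W_S;\p),\label{DV2}\\
\E\left[\p\cdot\zeta(X)-\log\langle\e^{\p\cdot\zeta}\rangle\right]&\le I(X;\p\,|\,W).\label{DV3}
\end{align}
Multiply \eqref{DV3} by $\theta\to0$ and use \eqref{eigen} and \eqref{channel}. The result is
\[
\theta\E F_\zeta(\p)-\Lambda\ge\Delta-o(\Delta).
\]
With \eqref{DV1} for $S=[0\,,1]$ this proves the first claim. With \eqref{DV2} it gives $\E\Phi(\p)\ge I(W_S;\p)-o(\Delta)$.

Now apply convexity at the points $0$, $\p$ and $k\p$, where $k>1$. Take expectations, use \eqref{DV1}, and divide by $\Delta$:
\[
\cI(S)+\sigma^2(S)\le k^{-1}\left(\cI(S)+k^2\sigma^2(S)\right).
\]
That is, $\cI(S)\le k\sigma^2(S)$. Let $k\downarrow1$.
\end{proof}

The next lemma says that this bound is nearly attained on the set where two tilted paths meet. Fix any unit mode $\ell$ and any $z\neq0$. Let $M_n$ be the union of the closed dyadic intervals of length $2^{-n}$ in which $X^z$ meets $X$.

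\begin{lemma}\label{lem:lower}
There are constants $\eta_n\to0$, independent of $\ell$ and $z$, such that for each $n$, w.h.p., $\cI(M_n)\ge\sigma^2(M_n)-2\eta_n$.
\end{lemma}

\begin{proof}
Put $\eta_n:=C2^{-n/3}$. Fix a possible value $S$ of $M_n$ with $\cI(S)<\sigma^2(S)-2\eta_n$. Let $\mathcal A$ be the open set of paths $Y$ such that $|Y_{ts}|>R$ on each closed dyadic interval of length $2^{-n}$ that is not contained in $S$, and
\[
|\zeta_S(Y)|<\eta_n\sqrt{d/\theta}.
\]
We have $|\zeta_S(Y)|\le\beta^{-1/2}\max_{s\in S}|\ell_s(Y)|$. So if $C$ is large, Lemma \ref{lem:reg}(iii) shows that w.h.p.\ $M_n=S$ implies $X^z\in X+\mathcal A$. Let $q$ be the Gibbs probability of $X+\mathcal A$. By \eqref{gap} and \eqref{avoid}, it suffices to prove that $\theta\E\log(1/q)\to\infty$.

Let $Z^*_{\mathcal A}$ be the mass of the measure $\e^{H^*}\nu$ restricted to $X+\mathcal A$, and let $\bar\zeta$ be the mean of $\zeta_S$ under its normalization. By Jensen's inequality,
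\[
F^*_{\zeta_S}(\p)\ge\log Z^*_{\mathcal A}+\p\cdot\bar\zeta-\tfrac12\sigma^2(S)|\p|^2 .
\]
The vector $\bar\zeta$ is independent of $N$, and lies within $\eta_n\sqrt{d/\theta}$ of $\zeta_S(X)$. So \eqref{eigen} gives $\theta\E[\p\cdot\bar\zeta]\ge2\Delta(\sigma^2(S)-\eta_n-o(1))$. Also
\[
\theta\E F^*_{\zeta_S}(\p)\le\Lambda+\E\Phi(\p)\le\theta\E F+\Delta(\cI(S)+o(1)).
\]
Lemma \ref{lem:harris} now yields
\[
\theta\E\log(1/q)\ge\theta\E[F-\log Z^*_{\mathcal A}]\ge\Delta\left(\sigma^2(S)-2\eta_n-\cI(S)-o(1)\right)\to\infty.\qedhere
\]
\end{proof}

\subsection{A common meeting time}

\begin{lemma}\label{lem:hub}
There is a nonrandom $s_1\in[0\,,1]$ with the following property. For all $\ell$, $z$ and $\delta>0$, w.h.p., either $X^z$ never meets $X$ or it meets $X$ within $\delta$ of $s_1$.
\end{lemma}

\begin{proof}
Let $\mathcal T_n$ consist of the nonempty unions $S$ of closed dyadic intervals of length $2^{-n}$ with $\cI(S)\ge\sigma^2(S)-2\eta_n$. It contains $[0\,,1]$. By Lemma \ref{lem:lower}, it is enough to find $s_1$ such that $\max_{S\in\mathcal T_n}\mathrm{dist}(s_1,S)\to0$ along a subsequence of $n$.

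Let $a(S)$ be the distance from $s_0$ to $(S\cap[0\,,s_0])\cup\{-\beta\}$. Let $b(S)\in[0\,,\infty]$ be the distance from $s_0$ to $S\cap[s_0\,,1]$. The formula for the variance of a Brownian bridge gives
\[
(\beta+s_0)(1-\sigma^2(S))=V(S):=V(a(S),b(S)),\qquad V(a,b):=\left(a^{-1}+b^{-1}\right)^{-1}.
\]
The function $V$ is continuous, strictly increasing in each variable where both are positive, and strictly supermodular. By \eqref{super} and Lemma \ref{lem:upper}, all $S,S'\in\mathcal T_n$ satisfy
\begin{equation}\label{sub}
V(S\cap S')+V(S\cup S')\le V(S)+V(S')+C\eta_n .
\end{equation}

Let $S_n$ maximize $V$ over $\mathcal T_n$, and pass to a subsequence along which $(a(S_n),b(S_n))\to(a,b)$. If $V(a,b)=0$ then $s_1:=s_0$ will do. Otherwise $a,b>0$. Since $S_n$ is nonempty, one of $s_0-a$ and $s_0+b$ lies in $[0\,,1]$; call it $s_1$.

Take any $S'_n\in\mathcal T_n$. Along a further subsequence, the distances for $S_n'$ tend to some $(a',b')$, and those for $S_n\cap S_n'$ tend to some $(a'',b'')\ge(a\vee a',b\vee b')$. By \eqref{sub} and supermodularity,
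\begin{align*}
V(a'',b'')+V(a\wedge a',b\wedge b')&\le V(a,b)+V(a',b')\\
&\le V(a\vee a',b\vee b')+V(a\wedge a',b\wedge b').
\end{align*}
So both inequalities are equalities. Strict monotonicity gives $(a'',b'')=(a\vee a',b\vee b')$. Strict supermodularity shows that $(a,b)$ and $(a',b')$ are ordered coordinatewise. The maximality of $S_n$ then forces $(a',b')\le(a,b)$.

Hence $(a'',b'')=(a,b)$. It follows that $S_n\cap S'_n$, and so $S_n'$, contains points that tend to $s_1$.
\end{proof}

From now on the tilts use the mode $\ell:=\ell_{s_1}/\sqrt{\beta+s_1}$. By \eqref{eigen} and Lemma \ref{lem:reg}(ii), along a subsequence
\[
\theta\E|\ell(X)|^2/d\to w\in[c(\zeta,\ell)^2,1]\subset(0\,,1].
\]
By Lemma \ref{lem:reg}(iv), and the comparability of the moments of a log-concave law, $|y(z)|^2/d\to w$ in probability for each $z$.

\begin{lemma}\label{lem:orth}
For all $z$ and $\delta>0$, w.h.p., either $X^z$ meets $X$ or $|y(0)\cdot y(z)|\le\delta d$.
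\end{lemma}

\begin{proof}
Fix a sign. Let $\mathcal B(X)$ be the set of paths $X'$ that never meet $X$ and satisfy $\pm\theta\,\ell(X)\cdot\ell(X')>\delta d$. Take $S=\varnothing$ and $p:=\pm\delta\ell(X)$. Then
\[
\theta\log\int_{\mathcal B(X)}\e^{H^*}\d\nu\le\theta F^*_\ell(p)+\tfrac12\delta^2|y(0)|^2-\delta^2d .
\]
The starred noise is independent of $p$, so $F_\ell^*(p)$ has the law of $F$. By Lemma \ref{lem:reg}(i), the right side is at most $\theta\E F-\delta^2d/3$ w.h.p. By Lemma \ref{lem:harris}, the same bound holds for the left side without the star. Since $\theta(F-\E F)=o(d)$ in probability, \eqref{avoid} applies.
\end{proof}

\subsection{Tightness and tails}

For $L>0$ put $\sF_0:=\Psi(0)$ and $\sF_L:=\Psi(Le_1)-L^2/2$. These have the same law, with median zero. The tilt $Le_1$ shifts $\sX^1_s$ by $Lc(\ell_s,\ell)\ge3\kappa L$, where $3\kappa:=\beta/\sqrt{1+\beta}$.

Define $\sF_0^\circ$ and $\sF_L^\circ$ by restricting the two partition functions to paths for which $\sX^1$ stays within $\kappa L$ of zero and of this shift, respectively. For large $d$ the two tubes are more than $R$ apart in the original units. So $\sF_0^\circ$ and $\sF_L^\circ$ are i.i.d.

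The tilt is bounded on the first tube, so $\sF_L\ge\sF_0^\circ-C_L$. If $\sF_0^\circ<\sF_0-1$, then $X$ leaves its tube with Gibbs probability at least $1/2$. Thus \eqref{slab} shows that for $x\ge-\infty$,
\begin{equation}\label{tube}
\P\{\sF_0>x,\ \sF_0^\circ<\sF_0-1\}\le CL^{-4}\P\{\sF_0>x\}+2\P(\{\sF_0>x\}\cap\mathcal R^c).
\end{equation}
The same bound holds for $\sF_L$, and with $1$ replaced by any fixed $\delta>0$. In particular,
\[
\P\{\sF_0^\circ>x\}\,\P\{\sF_L^\circ<x-C_L-1\}\le CL^{-4}+o(1).
\]
The choices $x=-2$ and $x=C_L+2$, with $L$ large, prove that $\sF_0$ is tight.

Next let $h(x):=\P\{\sF_0>x\}$. By Lemma \ref{lem:reg}(i), $\d\P_0/\d\P_\theta\le\exp(5\sqrt d-\sF_0)$. Hence $h(x)\le\e^{5\sqrt d-x}$, and for $x\ge0$ and large $d$ the last term of \eqref{tube} is at most $\e^{-d/2}$. Applying \eqref{tube} to both tubes, we find that for $x\ge C_L+2$,
\[
h(x)\le\left(CL^{-4}+h(x-1)\right)h(x-C_L-2)+2\e^{-d/2}.
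\]
The first factor is below $1/2$ when $L$ and $x$ are large. Iteration, together with the bound $\e^{5\sqrt d-x}$ for $x>d$, gives $h(x)\le C\e^{-x/C}$ uniformly in $d$.

Since $F$ is a convex function of the noise, Ehrhard's inequality \cite{Ehrhard} says that the standard normal quantile of $\P\{\sF_0\le x\}$ is concave in $x$. With tightness this gives a uniform Gaussian bound on the lower tail. So all moments of $\sF_0$ are bounded, and it remains to show that $\sF_0$ tends in law to a translate of $\Gamma$.

\subsection{The Poisson limit}

Let $\mathcal Q$ be the set of finitely supported rational sequences. For $z,z'\in\mathcal Q$ put
\[
\alpha(z):=\Psi(z)-z\cdot y(z),\qquad Q(z,z'):=y(z)\cdot y(z')/d .
\]
These variables and the coordinates of the $y(z)$ form a countable tight family. Pass to a limit in law and keep the notation. The limit has four properties.
\begin{enumerate}
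\item[(a)] $\Psi(z)=\max_{z'}[\alpha(z')+z\cdot y(z')]$, with the maximum attained at $z'=z$. This is \eqref{tangent}.
\item[(b)] $Q(z,z)=w$, and for each pair either $Q(z,z')=0$ or $y(z)=y(z')$. By shear invariance we may take $z'=0$. Then Lemmas \ref{lem:hub} and \ref{lem:orth} apply, and a meeting close to $s_1$ makes each coordinate of $y(z)-y(0)$ small. If $y(z)=y(z')$ then $\alpha(z)=\alpha(z')$ by (a).
\item[(c)] Let $z^1,\dots,z^r$ be supported in the first $k$ coordinates. Given the $\alpha(z^i)$ and the $Q(z^i,z^{i'})$, the vectors $(y_j(z^i))_{i\le r}$ for $j>k$ are i.i.d.\ centered Gaussian with covariance $Q$. This follows from invariance under rotations of the last $d-k$ coordinates.
\item[(d)] The law of the set $\mathcal N:=\{(\alpha(z),y(z)):z\in\mathcal Q\}$ is invariant under finite permutations of the coordinates. By shear invariance it is also invariant under $(\alpha,y)\mapsto(\alpha+y_1-\frac12\,,y-e_1)$.
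\end{enumerate}

By (b) and (c), distinct points among finitely many $(\alpha(z),y(z))$ carry independent $N(0,w)$ marks $y_j$ for all large $j$. If $\mathcal N$ had infinitely many points above some level with positive probability, then by (a) the variables $\Psi(e_j)$ would not be tight. But they all have the same law. So there are finitely many points above each level.

With probability as close to one as we like, the points above a given level are indexed by a fixed finite subset of $\mathcal Q$. Exchange the first coordinate with a distant one and use (c). We find that the marks $y_1$ of the points of $\mathcal N$ are i.i.d.\ $N(0,w)$ and independent of the heights $\alpha$.

By (d), the law of the point process of heights is unchanged when independent $N(-\frac12,w)$ variables are added to its points. Liggett's theorem \cite{Liggett}, in the form of \cite[Theorem 3.2]{BL}, states the following. A nonempty point process with this invariance, and with finitely many points above each level, is Poisson with a random intensity $\Xi w^{-1}\e^{-\alpha/w}\d\alpha$, where $0<\Xi<\infty$. Consequently $\P\{\sF_0\le x\}=\E\exp(-\Xi\e^{-x/w})$, and for integer $L$,
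\[
\P\{\sF_0\le x,\ \sF_L\le x\}=\E\exp\left(-c_L\Xi\e^{-x/w}\right),
\]
where $c_L:=\E\max(1,\e^{(Ly_1-L^2/2)/w})\to2$ as $L\to\infty$.

By \eqref{tube} and the independence of the tubes, this probability tends to $\P\{\sF_0\le x\}^2$. So $\exp(-\Xi\e^{-x/w})$ has variance zero, and $\Xi$ is constant. Thus the limit of $\sF_0$ is a translate of $w\Gamma$.

To see that $w=1$, apply \eqref{tangent} to the mode $\zeta$, with $z=0$ and $z'=e_1$. By Lemma \ref{lem:s0} and rotation invariance, $\sqrt\theta\,\zeta_1(X)$ tends to a standard normal variable $N_1$ that is independent of the limit of $\sF_0$. So $w\Gamma$ is stochastically larger than $w\Gamma+N_1-\frac12$. If $w<1$, exponential moments of an order $k\in(1\,,1/w)$ are finite, and give $1\ge\e^{k(k-1)/2}$, which is false. This proves \eqref{goal}.\qed

\section{Fractional moments in the dissipative phase}\label{sec:frac}

It remains to verify that \eqref{hyp} can be met. In this section $d,\phi,\lambda$ are fixed, and constants may depend on them.

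\begin{theorem}\label{th:frac}
If $f<0$, then $\lim_{t\to\infty}K(\vartheta)/t>0$ for every $\vartheta\in(0\,,1)$.
\end{theorem}

\begin{proof}
By Jensen's inequality $\log\E(m^0_t)^\vartheta$ is superadditive. Let $\gamma(\vartheta)$ be the limit, and so the supremum, of its ratio to $t$. The function $g(\vartheta):=\gamma(\vartheta)-\vartheta f$ is convex and $g(1)=-f>0$. Gaussian concentration gives $0\le g(\vartheta)\le\lambda^2\vartheta^2/2$.

\emph{Coarse graining.} Let $\mathsf u_{s,t}(x,y)$ be the fundamental solution of \eqref{SHE}, and $\mathsf u_t:=\mathsf u_{0,t}$. By shear invariance the law of $\mathsf w(x,y):=\mathsf u_t(x,y)/G_t(y-x)$ does not depend on $(x,y)$. By Jensen's inequality, $\E\mathsf w^\vartheta$ is at most $\E(m_t^0)^\vartheta$ and at most $\E m_t^\vartheta$.

For $t\ge3$ let $\bar{\mathsf w}$ be the conditional mean of $\mathsf w$ given the noise in $[1\,,t-1]$. Jensen's inequality gives $\E\bar{\mathsf w}^\vartheta\le\e^{\lambda^2}\E\mathsf w^\vartheta$. The function $\log\bar{\mathsf w}+(|x|^2+|y|^2)/2$ is convex. So on any unit cube of $\R^{2d}$, $\bar{\mathsf w}$ is at most $\e^{d/4}$ times its maximum over the vertices, and $\E\sup\bar{\mathsf w}^\vartheta\le C\E\mathsf w^\vartheta$ there.

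Write $m^0_{nt}$ as an average of products of $n$ independent factors $\mathsf w$. Replacing each by $\bar{\mathsf w}$ increases the moment of order $\vartheta$. Split the junction points into unit cubes and use the subadditivity of $x^\vartheta$. This gives
\[
\E(m^0_{nt})^\vartheta\le\left(Ct^{d(1-\vartheta)/2}\,\E\mathsf w^\vartheta\right)^n,
\]
and likewise $\E m_t^\vartheta\le Ct^d\E\mathsf w^\vartheta$. Hence
\begin{equation}\label{L}
-C\le L_t:=\log\E\mathsf u_t(0,0)^\vartheta+\tfrac d2\log t-t\gamma(\vartheta)\le\tfrac d2\log t,
\end{equation}
and $t^{-1}\log\E m_t^\vartheta\to\gamma(\vartheta)$. Letting $\vartheta\downarrow0$ and using $\E\log m_t\ge\E\log m_t^0$, we get $t^{-1}\E\log m_t\to f$. Thus $K(\vartheta)/t\to g(\vartheta)$.

Suppose that $g$ has a positive zero. Let $\vartheta_0<1$ be the largest one. Choose $\vartheta<\vartheta_0<\vartheta'<1$ so that
\begin{equation}\label{close}
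(1+d/2)\,\vartheta/\vartheta'>d/2 .
\end{equation}

\emph{A favorable event.} Let $\square:=[0\,,1]^d$ and $\Theta:=\e^{-fr}\iint_{\square^2}\mathsf u_r$. By Jensen's inequality and \eqref{L} at $\vartheta'$, $\E\Theta^{\vartheta'}$ grows exponentially in $r$. Also $\E\Theta\le\e^{|f|r}$. If $\P\{\Theta>\e^x\}\le M\e^{-\vartheta'x}$ for all $x\ge0$, then $\E\Theta^{\vartheta'}\le C(1+Mr)$. So for any $M$, once $r$ is large, this tail bound fails for some $x$.

It still fails when the paths are confined to a large ball. Add a unit of time at each end. In each of these the confined kernel, being continuous and positive, exceeds a constant on $\square^2$ with probability at least $1/2$. Take $M$ large enough to absorb the constants. We obtain $r,x>0$ and an event of probability $\e^{-\vartheta'x}$, determined by the noise in a bounded part of $[0\,,r]\times\R^d$, on which $\inf_{\square^2}\mathsf u_r\ge\e^{fr+x}$.

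Let $k:=\lceil(1+d/2)\log t/(\vartheta'x)\rceil$, and stack $k$ copies of this event in time. The resulting event has probability $\varpi\asymp t^{-1-d/2}$. Place independent translates $A_j$ of it at points $j=(s,y)$ of a grid in $[t/3\,,t/2]\times[0\,,\sqrt t]^d$. Their number $n$ can be taken of order $t^{1+d/2}/\log t$. On $A_j$,
\[
\mathsf u_t(0,0)\ge\e^{k(fr+x)}U_j,\qquad U_j:=\int_{y+\square}\mathsf u_s(0,\cdot)\int_{y+\square}\mathsf u_{s+kr,t}(\cdot\,,0).
\]
The two factors of $U_j$ and the event $A_j$ are independent.

\emph{A recursion.} Let $\#$ be the number of the $A_j$ that occur. Since $n\varpi\le1$ for large $t$, $\P\{\#>\log t\}$ decays faster than any power of $t$. By Jensen's inequality and shear invariance,
\[
\E U_j^\vartheta\ge C^{-1}\,\E\mathsf u_s(0,0)^\vartheta\,\E\mathsf u_{t-s-kr}(0,0)^\vartheta .
\]
Because $g(\vartheta_0)=0$, we also have $\E U_j^{\vartheta_0}\le\e^{\vartheta_0f(t-kr)}$. H\"older's inequality and \eqref{L} therefore give
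\[
\E[U_j^\vartheta;\,A_j,\ \#\le\log t]\ge\tfrac12\varpi\,\E U_j^\vartheta
\]
for large $t$. Summing over $j$, we obtain
\[
\E\mathsf u_t(0,0)^\vartheta\ge\frac{n\varpi}{2\log t}\,\e^{\vartheta k(fr+x)}\min_j\E U_j^\vartheta .
\]
In the notation of \eqref{L}, this reads
\[
L_t\ge2\min_{t/3\le s\le2t/3}L_s+\left[\left(1+\frac d2\right)\frac\vartheta{\vartheta'}-\frac d2-o(1)\right]\log t .
\]
By \eqref{close} and the lower bound in \eqref{L}, $L_t\ge1$ for all $t$ beyond some $t_0$. Then $L_t\ge2^i$ for $t\ge3^it_0$, which contradicts the upper bound in \eqref{L}.
\end{proof}

\end{document}
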